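\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{Proposition}[theorem]{Proposition}
\newtheorem{Question}[theorem]{Question}
\newtheorem{Corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\vol}{vol}

\title{Energy estimates for sets in convex position}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every finite set $A$ in convex position in $\R^n$, with $n\geq 2$, satisfies
\[ |\{(a_1,\dots,a_{2s})\in A^{2s} \ | \ a_1+\dots+a_s=a_{s+1}+\dots+a_{2s}\}| \ll_{n,s} |A|^{2s-\frac{n+1}{n-1}+\eta_s}, \]
where $\eta_s\to0$ as $s\to\infty$. The exponent $(n+1)/(n-1)$ is best possible, and so this determines the limiting growth rate of many-fold sumsets of convex sets in every dimension. No smoothness, algebraicity or separation is assumed. We also show that Andrews' bound for the number of vertices of a lattice polytope holds, up to an $\eps$ in the exponent, when the lattice is replaced by an arbitrary set with small doubling.
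\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the extent to which convexity obstructs additive structure in higher dimensions. Given a finite, non-empty set $A\subseteq\R^n$ and a natural number $s$, we write $sA=\{a_1+\dots+a_s \ | \ a_1,\dots,a_s\in A\}$ and
\[ E_s(A)=|\{(a_1,\dots,a_{2s})\in A^{2s} \ | \ a_1+\dots+a_s=a_{s+1}+\dots+a_{2s}\}|. \]
The Cauchy--Schwarz inequality relates the two through
\begin{equation}\label{cs}
E_s(A)\,|sA|\geq|A|^{2s}.
\end{equation}
We say that $A$ is in \emph{convex position} if none of its points lies in the convex hull of the others. The basic example is
\[ \mathcal P_M=\{(a,|a|^2) \ | \ a\in\{1,\dots,M\}^{n-1}\}, \]
which has $M^{n-1}$ elements and satisfies $|s\mathcal P_M|\ll_{n,s}M^{n+1}$.

A classical theorem of Andrews \cite{An} shows that a convex set cannot be packed into $\mathbb Z^n$ any more efficiently than this: a lattice polytope of volume $V>0$ has $O_n(V^{(n-1)/(n+1)})$ vertices. However, a set can have small sumsets without resembling a piece of a lattice. For instance, it may lie in a generalised arithmetic progression of large rank whose generators have unrelated sizes and directions. This leads to the following problem.

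\begin{Question}\label{q}
Let $n\geq2$ and $\eps>0$. Is there a natural number $s$ such that every finite set $A\subseteq\R^n$ in convex position satisfies
\[ |sA|\gg_{n,\eps}|A|^{\frac{n+1}{n-1}-\eps}, \quad\text{or even}\quad E_s(A)\ll_{n,\eps}|A|^{2s-\frac{n+1}{n-1}+\eps}\,? \]
\end{Question}

We have not seen the question recorded in this generality, but it is the many-fold form of two well-known lines of enquiry. The first is Erd\H{o}s' problem on sumsets of convex sequences. The incidence geometric method that Elekes, Nathanson and Ruzsa \cite{ENR} brought to this problem answers Question \ref{q} when $n=2$. Cushman, Demeter and Wu \cite{CDW} have recently gone much further in the plane, by showing that $E_3(A)\ll_\eps|A|^{3+\eps}$ for sets on strictly convex curves.

The second is discrete restriction theory. The decoupling theorem of Bourgain and Demeter \cite{BD} gives the energy bound in Question \ref{q} when $A$ is a maximal $\delta$-separated subset of a fixed, positively curved hypersurface, and these authors raised the problem of obtaining energy bounds without any separation. For the paraboloid in $\R^3$, such a bound follows from work of Pach and Sharir \cite{PS}. For varieties of bounded degree, one may use polynomial partitioning (see, for instance, \cite{Hu}).

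None of these methods applies to a general set in convex position when $n\geq3$, since translates of a convex surface can intersect in arbitrarily complicated ways. In that setting, we know of no earlier estimate which improves upon the trivial bound $|sA|\geq|A|$ by a power of $|A|$. Our main result answers Question \ref{q} affirmatively, in its stronger form and in every dimension.

\begin{theorem}\label{main}
Let $n\geq2$ and $s\geq3$, and let $A\subseteq\R^n$ be a finite, non-empty set in convex position. Then
\[ E_s(A)\ll_{n,s}|A|^{2s-\frac{n+1}{n-1}+\eta_s} \quad\text{and}\quad |sA|\gg_{n,s}|A|^{\frac{n+1}{n-1}-\eta_s}, \]
where $\eta_s\ll_n\log\log s/\log s$.
\end{theorem}

Applying \eqref{cs} to $\mathcal P_M$, we see that $(n+1)/(n-1)$ cannot be replaced by any larger number. Closely related to Theorem \ref{main} is a version of Andrews' theorem in which there is no lattice.

\begin{theorem}\label{andrews}
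Let $n\geq2$ and $\eps>0$. There exists $C=C(n,\eps)$ such that the following holds. If $A,B\subseteq\R^n$ are finite, non-empty sets, with $A$ in convex position and $|A+B|\leq K|B|$, then
\[ |A|\leq CK^C|B|^{\frac{n-1}{n+1}+\eps}. \]
\end{theorem}

In particular, this bounds the largest subset in convex position of any set $B$ with $|B+B|\leq K|B|$. The exponent of $|B|$ is again sharp apart from the $\eps$. For two summands, we obtain a power saving.

\begin{Corollary}\label{two}
For every $n\geq2$ there exists $c_n>0$ such that every finite set $A\subseteq\R^n$ in convex position satisfies $E_2(A)\ll_n|A|^{3-c_n}$ and $|A+A|\gg_n|A|^{1+c_n}$.
\end{Corollary}

Our strategy comes from Mudgal's work on $k$-convex sets of real numbers \cite[Theorem 1.6 and Proposition 2.3]{Mu}. His idea is that if $E_s(A)$ is within a fixed power of its trivial bound for a very large $s$, then at some stage further summands must stop having an effect. The popular sums at that stage behave like a group, and one may then appeal to a theorem about sets which are additively structured. We use an entropic form of this idea in \S4. In \cite{Mu}, the theorem about structured sets was already available, and it depended on the ordering of $\R$. Most of our effort goes into proving a substitute in $\R^n$, which we state as Proposition \ref{key}.

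The rest of the paper is arranged as follows. In \S2, we give two further applications and state Proposition \ref{key}, and in \S3, we collect some facts about entropy and convex bodies. Assuming the proposition, we prove our many-fold energy estimates in \S4, and Theorem \ref{andrews} and Corollary \ref{two} in \S5. We prepare two local estimates in \S6, and we combine them in \S7 to prove Proposition \ref{key}.

\medskip
\textbf{Notation.} We write $X\ll_zY$, $Y\gg_zX$ or $X=O_z(Y)$ when $|X|\leq CY$ for some $C$ depending only on $z$. Logarithms are natural unless a base is shown, and all random variables take finitely many values. For a finite, non-empty set $Y\subseteq\R^n$, we denote its convex hull by $[Y]$, and we put $K(Y)=[Y]-[Y]$. The dimension of $Y$ is that of its affine hull, and $\vol_m$ denotes $m$-dimensional volume. A \emph{symmetric set} is a non-empty, compact, convex set $B$ with $B=-B$, possibly with empty interior, and for such a set, $tB$ denotes its dilate by $t$.

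\section{Further applications and discussion}

Our first application concerns unit distances. A set $B\subseteq\R^4$ may determine $\gg|B|^2$ of these, even in the Euclidean norm. For sets with small doubling, we can find the correct exponent over all strictly convex norms.

\begin{Corollary}\label{unit}
Let $n\geq2$, let $\eps>0$, and let $\|\cdot\|$ be a strictly convex norm on $\R^n$. If $B\subseteq\R^n$ is a finite set with $|B+B|\leq K|B|$, then
\[ |\{(b,b')\in B^2 \ | \ \|b-b'\|=1\}|\ll_{n,\eps}K^{O_{n,\eps}(1)}|B|^{\frac{2n}{n+1}+\eps}. \]
\end{Corollary}

\begin{proof}
The set $A$ of unit vectors in $B-B$ is in convex position, and the Pl\"unnecke--Ruzsa inequality \cite[Corollary 6.29]{TV} gives $|A+B|\leq|2B-B|\leq K^3|B|$. There are at most $|A||B|$ pairs to be counted, so the result follows from Theorem \ref{andrews}.
\end{proof}

The exponent $2n/(n+1)$ is attained by a construction of Valtr (see \cite{IS}). There, the unit ball is $\{(x,t) \ | \ |t|\leq1-|x|^2\}$, and $B$ is the part of $(M^{-1}\mathbb Z)^{n-1}\times M^{-2}\mathbb Z$ lying in the unit cube.

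Our method also applies to Vinogradov's system. For a finite set $A\subseteq\R$, let $J_{s,k}(A)$ count the solutions in $A^{2s}$ of
\[ a_1^j+\dots+a_s^j=a_{s+1}^j+\dots+a_{2s}^j\qquad(1\leq j\leq k). \]

\begin{theorem}\label{vino}
Let $k\geq2$ and $s\geq3$. Then every finite, non-empty set $A\subseteq\R$ satisfies
\[ J_{s,k}(A)\ll_{k,s}|A|^{2s-k(k+1)/2+\eta_s}, \]
where $\eta_s\ll_k\log\log s/\log s$.
\end{theorem}

Sharper bounds are known when $A$ is an interval of integers \cite{BDG,Wo} and when $k=2$ \cite{CDW}. The feature of Theorem \ref{vino} is that it holds for every $k$ with no dependence on the diameter or the spacing of $A$.

All of these results rest on a single geometric property. Let $\theta\in[0,1]$ and $\Lambda\geq1$. We call a finite set $A\subseteq\R^n$ \emph{$(\theta,\Lambda)$-thin} if, for every $\delta\in(0,1)$, every subset $Y\subseteq A$ of dimension $m\geq1$ is a union of at most $\Lambda\delta^{-\theta}$ sets $Z$ satisfying
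\[ \vol_m[Z]\leq\delta\vol_m[Y]. \]
We use $H$ and $I$ to denote Shannon entropy and mutual information.

\begin{Proposition}\label{key}
Let $A\subseteq\R^n$ be $(\theta,\Lambda)$-thin, and let $X$ and $S$ be random variables, not necessarily independent, with values in $A$ and $\R^n$ respectively. Then for every $\eps\in(0,1)$, we have
\[ H(X)\leq(\theta+\eps)H(S)+(2/\eps)^{C/\eps}\big(I(X;S)+I(X;S+X)+1\big), \]
where $C$ depends only on $n$ and $\Lambda$.
\end{Proposition}

To prove this, we locate $X$ in smaller and smaller pieces of $A$. A typical step shrinks the volume of the convex hull by a factor of $\delta$, and it uses up at most about $\theta\log(1/\delta)$ of the entropy of $X$. If the outcome of the step is almost independent of both $S$ and $S+X$, then the law of $S$ is almost invariant under differences of points of the current piece. This forces $S$ to carry entropy about $\log(1/\delta)$ at a corresponding range of scales.

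The principle that such invariance makes $S$ uniform wherever $X$ branches is due to Hochman \cite{Ho}, and the accumulation of volume factors along a chain of rescalings goes back to Linnik's treatment of Vinogradov's mean value \cite{Li}. The errors in Hochman's theorem are proportional to the number of dyadic scales involved, over which we have no control. We therefore let the distribution of $X$ choose both the scales and the shapes, and we give a separate argument for distributions that are spread thinly across many scales.

We end this section by noting what we do not prove. Our argument does not allow $\eta_s$ to be taken arbitrarily small for a fixed value of $s$, as \cite{CDW} does in the plane. Thus the optimal value of $c_n$ in Corollary \ref{two}, for instance, is not determined here.

\section{Preliminaries}

We use the standard properties of entropy freely (see \cite{CT}). If $S$ has law $\nu$ and conditional laws $\nu_w$ given $W=w$, then $I(W;S)=\E\,D(\nu_W\|\nu)$, where $D$ is relative entropy. Pinsker's inequality states that $|\nu'(\Omega)-\nu(\Omega)|\leq(D(\nu'\|\nu)/2)^{1/2}$ for every set $\Omega$. We also need two consequences of Jensen's inequality. First, for $F\geq0$, we have
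\begin{equation}\label{gibbs}
\sum_x\nu'(x)\log F(x)\leq D(\nu'\|\nu)+\log\sum_x\nu(x)F(x).
\end{equation}
Secondly, if $q_j(z)\geq0$ and $\sum_jq_j(z)\leq M$ for every $z$, then
\begin{equation}\label{code}
H(J\mid Z)\leq\log M-\E\log q_J(Z).
\end{equation}

The following standard covering argument lets us dilate a symmetric set at a bounded cost, whatever its shape.

\begin{lemma}\label{dbl}
Let $S$ take values in $\R^n$ and have law $\nu$, and let $W$ be another random variable. For each value $w$ of $W$, let $B_w$ be a symmetric set and let $\lambda_w$ be a finitely supported probability measure. Then for every $t\geq1$, we have
\[ \E\log\frac{\lambda_W(S+tB_W)}{\nu(S+B_W)}\leq I(W;S)+n\log(5t). \]
\end{lemma}

\begin{proof}
Fix $w$, and write $B=B_w$ and $\lambda=\lambda_w$. A volume argument in the span of $B$ shows that $tB$ is covered by at most $(4t+1)^n$ translates of $B/2$. If $Q$ is any translate of $B/2$ and $x\in Q$, then $Q\subseteq x+B$, and so $\sum_{x\in Q}\nu(x)/\nu(x+B)\leq1$. Here and below, $x$ runs over the support of $\nu$. It follows that
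\[ \sum_x\nu(x)\frac{\lambda(x+tB)}{\nu(x+B)}=\sum_y\lambda(y)\sum_{x\in y+tB}\frac{\nu(x)}{\nu(x+B)}\leq(5t)^n. \]
We now apply \eqref{gibbs} with $\nu'=\nu_w$, and average over $w$.
\end{proof}

Next, we record two facts from convex geometry.

\begin{lemma}\label{simplex}
Let $Y$ be a finite set of dimension $m\geq1$. Then some simplex with vertices in $Y$, some simplex containing $Y$, and the set $K(Y)$ all have $m$-volume comparable to $\vol_m[Y]$, with constants depending only on $m$. Moreover, there are affine coordinates on the affine hull of $Y$ in which $[-c,c]^m\subseteq[Y]\subseteq[-1,1]^m$, where $c=c(m)>0$.
\end{lemma}

\begin{proof}
Take a simplex of largest volume with vertices in $Y$. By maximality, the barycentric coordinates of every point of $Y$ are at most $1$ in absolute value. Thus $[Y]$ lies between this simplex and its dilate by a factor of $m+2$ about its centroid, which gives all of the assertions.
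\end{proof}

\begin{lemma}\label{caps}
Let $m\geq2$ and $\delta\in(0,1)$. The boundary of a convex body of volume $1$ in $\R^m$ can be covered by $O_m(\delta^{-(m-1)/(m+1)})$ convex sets, each of volume at most $\delta$.
\end{lemma}

This is a consequence of the economic cap covering theorem of B\'ar\'any and Larman \cite{BL} (see also \cite{Ba}). Indeed, let $\Omega(t)$ be the union of all the caps of volume at most $t$ that half-spaces cut from the body, and note that $\Omega(t)$ contains the boundary. For $t\leq t_0(m)$, their results show that $\Omega(t)$ is covered by $O_m(t^{-1}\vol_m\Omega(t))$ caps of volume $O_m(t)$, and that $\vol_m\Omega(t)\ll_mt^{2/(m+1)}$. One then takes $t$ to be a small multiple of $\delta$.

\begin{lemma}\label{thin}
Let $n\geq2$. Every finite set in convex position in $\R^n$ is $(\frac{n-1}{n+1},O_n(1))$-thin. Every finite subset of the curve $\gamma(t)=(t,t^2,\dots,t^n)$ is $(\frac{2}{n(n+1)},O_n(1))$-thin.
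\end{lemma}

\begin{proof}
Let $Y$ be in convex position and have dimension $m$. If $m=1$, then $|Y|=2$, and we split $Y$ into singletons. Otherwise, $Y$ lies on the relative boundary of $[Y]$, and we apply Lemma \ref{caps}, noting that $(m-1)/(m+1)\leq(n-1)/(n+1)$.

Now let $Y$ lie on $\gamma$. If its dimension is less than $n$, then $|Y|\leq n$, and we again use singletons. Otherwise, let $\Sigma$ be a simplex containing $Y$ with $\vol_n\Sigma\ll_n\vol_n[Y]$. The set of $t$ with $\gamma(t)\in\Sigma$ is a union of $O_n(1)$ compact intervals, as it is defined by $n+1$ polynomial inequalities of degree at most $n$. By the affine symmetries of $\gamma$, the convex hull of the arc over an interval of length $l$ has volume $c(n)l^{n(n+1)/2}$. It therefore suffices to cut each of our intervals into $O_n(\delta^{-2/(n(n+1))})$ equal pieces.
\end{proof}

\section{Proofs of Theorems \ref{main} and \ref{vino}}

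We begin with our version of the idea behind \cite[Proposition 2.3]{Mu}. Popular sums are selected by choosing a solution at random, and we look for a stage at which one more summand has little effect.

\begin{lemma}\label{stage}
Let $A\subseteq\R^n$ be finite and non-empty, let $s\geq2$, and write $E_s(A)=|A|^{2s}\exp(-\Delta)$. Then there are random variables $X$ and $S$, with $X$ taking values in $A$, such that $H(S)\leq\Delta$ and
\[ \big(\log|A|-H(X)\big)+I(X;S)+I(X;S+X)\leq\Delta/s. \]
\end{lemma}

\begin{proof}
Let $(X_1,\dots,X_{2s})$ be uniformly distributed on the solutions counted by $E_s(A)$. Put $S_j=X_1+\dots+X_j$, with $S_0=0$, and let $\mathcal D=s\log|A|-H(X_1,\dots,X_s)$. The two halves of a solution have the same law, and each determines $S_s$. Hence $\log E_s(A)\leq2H(X_1,\dots,X_s)-H(S_s)$, that is,
\begin{equation}\label{delta}
2\mathcal D+H(S_s)\leq\Delta.
\end{equation}
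For $1\leq j\leq s$, consider the non-negative numbers
\[ d_j=\log|A|-H(X_j),\qquad a_j=I(X_j;S_{j-1}),\qquad b_j=I(X_j;S_j). \]
Since $H(X_j\mid X_1,\dots,X_{j-1})\leq H(X_j\mid S_{j-1})$, the chain rule gives $\sum_j(d_j+a_j)\leq\mathcal D$. Since $H(S_j\mid X_j)=H(S_{j-1}\mid X_j)$, we also have $b_j-a_j=H(S_j)-H(S_{j-1})$. Together with \eqref{delta}, these relations show that
\[ \sum_{j=1}^s(d_j+a_j+b_j)\leq\Delta \quad\text{and}\quad H(S_{j-1})\leq H(S_s)+\sum_{i=j}^sa_i\leq\Delta. \]
We take $X=X_j$ and $S=S_{j-1}$, where $j$ minimises $d_j+a_j+b_j$.
\end{proof}

\begin{proof}[Proofs of Theorems \ref{main} and \ref{vino}]
Let $A$ be $(\theta,\Lambda)$-thin with $\theta>0$. Lemma \ref{stage} and Proposition \ref{key} give
\[ \log|A|\leq\Delta/s+(\theta+\eps)\Delta+(2/\eps)^{C/\eps}(\Delta/s+1). \]
When $s$ is large in terms of $n$ and $\Lambda$, we may choose $\eps$ to be a constant multiple of $\log\log s/\log s$ in such a way that $(2/\eps)^{C/\eps}\leq s^{1/2}$. We then have $\log|A|\leq(\theta+2\eps)\Delta+s^{1/2}$, and so
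\[ E_s(A)\ll_{s,\theta}|A|^{2s-1/\theta+2\eps/\theta^2}. \]
Both energy estimates now follow from Lemma \ref{thin}, since $J_{s,k}(A)=E_s(\gamma(A))$ with $n=k$. For bounded $s$, they are trivial once the constant in the bound for $\eta_s$ is large enough. The sumset estimate follows from \eqref{cs}.
\end{proof}

\section{Proof of Theorem \ref{andrews}}

We may assume that $\eps<1$. Let $X$ and $S$ be independent and uniformly distributed on $A$ and $B$. Then $I(X;S)=0$, while
\[ I(X;S+X)=H(S+X)-H(S)\leq\log K. \]
Theorem \ref{andrews} follows upon applying Lemma \ref{thin} and Proposition \ref{key}, and exponentiating.

\begin{proof}[Proof of Corollary \ref{two}]
Write $E_2(A)=|A|^3/K$. The Balog--Szemer\'edi--Gowers theorem \cite[\S2.5]{TV} supplies $A'\subseteq A$ with $|A'|\gg K^{-O(1)}|A|$ and $|A'+A'|\ll K^{O(1)}|A'|$. We apply Theorem \ref{andrews} with both sets equal to $A'$ and with $\eps=1/(n+1)$. This gives $|A'|^{1/(n+1)}\ll_nK^{O_n(1)}$, whence $K\gg_n|A|^{c_n}$. The bound for $|A+A|$ follows from \eqref{cs}.
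\end{proof}

\section{Set up for the multiscale argument}

From now on, all constants may depend on $n$ and $\Lambda$, and $\eps$ is sufficiently small in terms of these. We set
\[ \delta=\eps^{1/\eps} \quad\text{and}\quad L=\delta^{-3}. \]
Let $X$ be a random variable with support $Y\subseteq\R^n$, and let $S$ be a random variable in $\R^n$ with law $\nu$. Given a partition of $Y$, we write $W$ for the part containing $X$. We define the \emph{defect} and the \emph{gain} of the partition by
\[ e=I(W;S)+I(W;S+X) \quad\text{and}\quad g=\E\log\frac{\nu(S+5LK(Y))}{\nu(S+LK(W))}. \]
Since $K(W)\subseteq K(Y)$, the logarithm here is never negative.

Our first lemma shows that the order of magnitude of an affine function of $X$ is inexpensive to reveal. We use the conventions $\lfloor\log_20\rfloor=-\infty$ and $2^{-\infty}=0$.

\begin{lemma}\label{lac}
Let $f$ be an affine function on $\R^n$, and partition $Y$ according to the value of $J=\lfloor\log_2|f(X)|\rfloor$. Then there is a constant $C_0$ such that
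\[ H(W)\leq\eps g+2e+C_0\log(1/\eps). \]
\end{lemma}

\begin{proof}
Put $Z=S+X$ and $a=I(W;S)$. We will bound $H(J\mid Z)$ by means of \eqref{code}. For a value $z$ of $Z$, let $\Omega_z=z-[Y]+K(Y)$. Let $r_i$ be the proportion of the $\nu$-mass of $\Omega_z$ carried by those $x$ with $\lfloor\log_2|f(z-x)|\rfloor=i$, and let $R_i=\sum_{i'\leq i}r_{i'}$. We define
\[ p_j(z)=\sum_{i\in\{j-1,j,j+1\}}r_i \quad\text{and}\quad P_j(z)=R_{j+1}, \]
both of which equal $r_{-\infty}$ when $j=-\infty$. Omitting terms that vanish, we have
\[ \sum_jp_j(z)P_j(z)^{\eps-1}\leq3\sum_ir_iR_i^{\eps-1}\leq3\int_0^1t^{\eps-1}\,dt=3/\eps. \]
Therefore
\begin{equation}\label{hj}
H(J\mid Z)\leq\log(3/\eps)+\E\log\frac{P_J(Z)}{p_J(Z)}+\eps\,\E\log\frac1{P_J(Z)}.
\end{equation}

Let $\ell$ be the linear part of $f$, and let $K_j=\{v\in K(Y) \ | \ |\ell(v)|\leq2^{j-1}\}$. We have $S+K(Y)\subseteq\Omega_Z\subseteq S+2K(Y)$, and if $x=S+v$, then $f(Z-x)=f(X)-\ell(v)$. Thus every point of $S+K_J$ contributes to $p_J(Z)$, while every point contributing to $P_J(Z)$ lies in $S+12K_J$. In other words,
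\[ \nu(S+K_J)\leq\nu(\Omega_Z)p_J(Z)\leq\nu(\Omega_Z)P_J(Z)\leq\nu(S+12K_J). \]
By Lemma \ref{dbl}, the first expectation in \eqref{hj} is at most $a+n\log60$. Next, since $K(W)\subseteq8K_J$, we have
\[ \frac1{P_J(Z)}\leq\frac{\nu(S+2K(Y))}{\nu(S+K_J)}\leq\frac{\nu(S+5LK(Y))}{\nu(S+LK(W))}\cdot\frac{\nu(S+8LK_J)}{\nu(S+K_J)}. \]
The same lemma now bounds the second expectation by $g+a+n\log(40L)$. The result follows, because $H(W)=I(W;Z)+H(J\mid Z)$ and $\eps\log L=3\log(1/\eps)$.
\end{proof}

Our second lemma converts a small defect into a large gain.

\begin{lemma}\label{smooth}
Let $Y_0,\dots,Y_m$ be parts of a partition of $Y$, each having probability at least $\eta$. Let $y_i\in Y_i$, and let $N$ be a symmetric set containing every $K(Y_i)$. Let $T\geq1$, let $U$ be a non-empty set of vectors of the form $\sum_{i=1}^mt_i(y_i-y_0)$, with $t_i\in\mathbb Z$ and $\sum_i|t_i|\leq T$, and let $P$ be a symmetric set with $U\subseteq P\subseteq LK(Y)$.

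Given $0<\beta<\eps$, call a part $Z$ good if there is a symmetric set $B$ such that
\[ LK(Z)\cup2TN\subseteq B\subseteq P \]
and no translate of $2B$ contains more than $\beta|U|$ points of $U$. If $W$ is good with probability at least $1-2\eps$, and if $e\leq\eta\eps^2/T^2$, then
\[ g\geq(1-8\eps)\log(\eps/\beta). \]
\end{lemma}

\begin{proof}
Put $\tau=\eps/T$. By Pinsker's inequality, conditioning on $W=Y_i$ changes the probability of an event concerning only $S$, or only $S+X$, by at most $\tau$. As $Y_i\subseteq y_i+N$, it follows that for every set $\Xi$ and all $i,k$, we have
\begin{align*}
\nu(\Xi)&\leq\PP(S+X\in\Xi+y_i+N\mid W=Y_i)+\tau\\
&\leq\PP(S+X\in\Xi+y_i+N\mid W=Y_k)+3\tau\\
&\leq\nu(\Xi+y_i-y_k+2N)+4\tau.
\end{align*}
Fix a good part $Z$ and a corresponding set $B$. Iterating the above at most $T$ times, we find that
\begin{equation}\label{inv}
\nu(\Xi)\leq\nu(\Xi+u+B)+4\eps\qquad(u\in U).
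\end{equation}

Let $\Xi_Z$ be the set of $x$ in the support of $\nu$ for which $\nu(x+B)\geq(\beta/\eps)\nu(x+5P)$. Fix $x$ in the support of $\nu$, and suppose that $x\in x'+u+B$ for some $x'\in\Xi_Z$ and $u\in U$. Then $x-x'\in2P$, and so
\[ \nu(x-u+2B)\geq\nu(x'+B)\geq(\beta/\eps)\nu(x'+5P)\geq(\beta/\eps)\nu(x+3P). \]
On the other hand, the sets $x-u+2B$ lie in $x+3P$ and cover no point more than $\beta|U|$ times, whence
\[ \sum_{u\in U}\nu(x-u+2B)\leq\beta|U|\,\nu(x+3P). \]
Consequently, $x\in\Xi_Z+u+B$ for at most $\eps|U|$ values of $u$. Averaging \eqref{inv} over $U$, we conclude that $\nu(\Xi_Z)\leq5\eps$.

By Pinsker's inequality again, the law of $(W,S)$ is within $\eps$ of the product of its marginals. Hence, with probability at least $1-8\eps$, the part $W$ is good and $S\notin\Xi_W$. When this happens, the logarithm in the definition of $g$ is at least $\log(\eps/\beta)$, and it is non-negative otherwise.
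\end{proof}

\section{Proof of Proposition \ref{key}}

We retain the notation of \S6, and we first construct a single step of our decomposition.

\begin{lemma}\label{local}
There is a constant $C_1\geq2$ such that the following holds, with $\theta'=\theta+C_1\eps$. If $Y$ is $(\theta,\Lambda)$-thin and $\PP(X=y)<1/2$ for every $y\in Y$, then $Y$ has a partition into at least two non-empty parts for which
\begin{equation}\label{loc}
H(W)\leq\theta'(g-4n)+\delta^{-C_1}e.
\end{equation}
\end{lemma}

\begin{proof}
As $\eps$ is small, we have $2\eps\leq\theta'\leq2$. Put $C_2=2C_0+8n$. Suppose first that for some affine function $f$, the partition in Lemma \ref{lac} has $H(W)>C_2\log(1/\eps)$. Doubling the conclusion of that lemma and subtracting $H(W)$ gives $H(W)\leq2\eps g+4e-8n$, which implies \eqref{loc}. Hence we may assume that
\begin{equation}\label{nonlac}
H\big(\lfloor\log_2|f(X)|\rfloor\big)\leq C_2\log(1/\eps)\quad\text{for every affine function }f.
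\end{equation}

Under this assumption, we will construct a partition with at least $2$ and at most $\Lambda\delta^{-\theta}+n+2$ parts, together with data as in Lemma \ref{smooth}, such that $W$ is good with probability at least $1-2\eps$ and
\begin{equation}\label{data}
\eta\geq\delta^{O(1)},\qquad T\leq\delta^{-O(1)},\qquad\beta\ll\delta.
\end{equation}
To see that this suffices, note that such a partition has $H(W)\leq\theta\log(1/\delta)+O(1)$. If $e\leq\eta\eps^2/T^2$, then Lemma \ref{smooth} and the relation $\log(1/\eps)=\eps\log(1/\delta)$ give
\[ g-4n\geq(1-O(\eps))\log(1/\delta), \]
and so $H(W)\leq\theta'(g-4n)$ for a suitable $C_1$. Otherwise, we have $e\geq\delta^{O(1)}$, whence $H(W)+8n\leq\delta^{-C_1}e$ for a suitable $C_1$. In either case, \eqref{loc} holds.

Among the subsets of $Y$ having probability at least $1-2\eps$, consider those of the least dimension $m$, and let $Y^*$ be one of these for which $\vol_m[Y^*]$ is minimal. Our hypothesis on $X$ ensures that $m\geq1$. Let $R$ be the power of $2$ in $[2/\delta,4/\delta)$. We divide into two cases.

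\medskip
\emph{Case 1: some affine function $f$ has $|f|\leq1$ on $Y^*$ and $\PP(|f(X)|\geq R)\geq\eps/n$.} By \eqref{nonlac}, there is an integer $j$ with $2^j\geq R$ such that
\[ \PP(2^j\leq|f(X)|<2^{j+1})\geq\exp\big(-nC_2\eps^{-1}\log(1/\eps)\big)=\delta^{nC_2}. \]
Subdividing this range, we obtain a set $Y_1\subseteq Y$ of probability $\gg\delta^{nC_2+1}$, on which $|f|\geq2^j$ and $f$ varies by at most $\delta2^j$. Our parts are $Y_0=Y^*$, the set $Y_1$, and the rest of $Y$ if this is non-empty. Let $\ell$ be the linear part of $f$, choose any $y_0\in Y_0$ and $y_1\in Y_1$, and set
\begin{gather*}
N=\{v\in K(Y) \ | \ |\ell(v)|\leq\delta2^j\},\qquad P=LK(Y),\qquad B=LN,\\
T=\lfloor L/2\rfloor,\qquad U=\{t(y_1-y_0) \ | \ t=0,1,\dots,T\}.
\end{gather*}
Since $\delta2^j\geq2$, the set $N$ contains both $K(Y_0)$ and $K(Y_1)$. Since $|\ell(y_1-y_0)|\geq2^{j-1}$, a translate of $2B$ contains at most $8L\delta+1\ll\delta|U|$ points of $U$. Thus $Y_0$ is good, and \eqref{data} holds.

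\medskip
\emph{Case 2: there is no such function.} By Lemma \ref{simplex}, we may choose affine coordinates on $\R^n$ in which the affine hull of $Y^*$ is $\R^m\times\{0\}$, which we identify with $\R^m$, and in which
\[ [-c,c]^m\subseteq[Y^*]\subseteq[-1,1]^m. \]
We scale the last $n-m$ coordinates so that their non-zero values on $Y$ are at least $R$ in absolute value. As none of the $n$ coordinate functions falls under Case 1, we have $\PP(X\in[-R,R]^m)\geq1-\eps$.

Put $\rho=\delta^{n+2}$, and partition $[-R,R]^m$ into $Q\leq\delta^{-O(1)}$ cubes of side at most $\rho$. Call a cube heavy if it contains $X$ with probability at least $\eta=\eps/Q$. The points of $Y$ lying in heavy cubes form a set of probability at least $1-2\eps$. By our choice of $Y^*$, this set has dimension $m$, and its convex hull has volume at least $\vol_m[Y^*]\gg1$. Lemma \ref{simplex} therefore gives points $y_0,\dots,y_m\in Y$, lying in heavy cubes, such that the vectors $v_i=y_i-y_0$ satisfy
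\begin{equation}\label{det}
|v_i|\ll R \quad\text{and}\quad |\det(v_1,\dots,v_m)|\gg1.
\end{equation}
These points lie in distinct cubes, since otherwise the determinant would be $O(\rho R^{m-1})=O(\delta^3)$. Let $Y_i$ be the set of points of $Y$ in the cube containing $y_i$.

By thinness, we may partition $Y^*\setminus(Y_0\cup\dots\cup Y_m)$ into at most $\Lambda\delta^{-\theta}$ sets $Z$ with $\vol_m[Z]\ll\delta$. Our parts are these sets, the sets $Y_0,\dots,Y_m$, and the rest of $Y$ if this is non-empty. The last part has probability at most $2\eps$, and we will show that all of the others are good.

Let $\Gamma$ be the lattice generated by $v_1,\dots,v_m$, and set
\[ N=[-\rho,\rho]^m,\qquad P=LK(Y^*),\qquad U=\Gamma\cap P. \]
By \eqref{det} and Cramer's rule, we may take $T\ll LR^{m-1}$. Then $T\rho\ll L\delta^3$, and so $2TN\subseteq\delta P$. The fundamental domain $\Pi=\{\sum_i\lambda_iv_i \ | \ |\lambda_i|\leq1/2\}$ has diameter $O(\delta^{-1})$, while $\delta P$ contains a cube about the origin of side $\gg\delta^{-2}$. Hence we also have $\Pi\subseteq\delta P$.

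Let $Z$ be any part other than the last. Then $K(Z)\subseteq K(Y^*)$ and $\vol_mK(Z)\ll\delta$, either by Lemma \ref{simplex} or because $K(Z)\subseteq N$. Let $B$ be the convex hull of $LK(Z)\cup\delta P$, so that $B\subseteq P$. Passing to the $O(\delta)$-neighbourhood of a convex subset of $[-2,2]^m$ increases its volume by $O(\delta)$, and thus
\[ \vol_mB\leq L^m\vol_m\big(K(Z)+\delta K(Y^*)\big)\ll\delta L^m\ll\delta\vol_mP. \]
Since $\Pi\subseteq B$, a translate of $2B$ contains at most $\vol_m(3B)/\vol_m\Pi$ points of $\Gamma$. Since $\Pi\subseteq P/2$, the set $U+\Pi$ covers $P/2$, whence $|U|\geq\vol_m(P/2)/\vol_m\Pi$. It follows that $Z$ is good with $\beta\ll\delta$, and so \eqref{data} holds in this case as well.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
We build a tree of subsets of $A$, whose root is the support of $X$ and whose leaves are singletons. At a node $Y$ with $|Y|\geq2$, we condition the pair $(X,S)$ on the event $X\in Y$. If some point $y$ has conditional probability at least $1/2$, we call $Y$ \emph{atomic}, and we take its children to be $\{y\}$ and $Y\setminus\{y\}$. Otherwise, its children are the parts given by Lemma \ref{local}, which applies because subsets of thin sets are thin.

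Let $\pi_Y=\PP(X\in Y)$, and let $\nu_Y$ be the conditional law of $S$. For an internal node $Y$, let $h_Y$, $a_Y$, $e_Y$ and $g_Y$ denote the quantities $H(W)$, $I(W;S)$, $e$ and $g$, all computed conditionally on $X\in Y$. With sums running over the internal nodes, the chain rule gives
\begin{equation}\label{chain}
\begin{gathered}
\sum_Y\pi_Yh_Y=H(X),\qquad\sum_Y\pi_Ya_Y=I(X;S),\\
\sum_Y\pi_Ye_Y=I(X;S)+I(X;S+X).
\end{gathered}
\end{equation}

In order to sum the gains, we define
\[ \Phi(Y)=-\E\big[\log\nu_Y(S+5LK(Y))\mid X\in Y\big]. \]
This is non-negative at the root, and its average over the leaves is $H(S\mid X)$. At an internal node $Y$, we apply Lemma \ref{dbl} with $\nu=\nu_Y$, with $\lambda_W=\nu_W$ and $B_W=LK(W)$, and with $t=5$. As $\log25<4$, this gives
\[ \E[\Phi(W)\mid X\in Y]\geq\Phi(Y)+g_Y-a_Y-4n. \]
We multiply by $\pi_Y$ and sum over $Y$. The terms involving $\Phi$ telescope, and so \eqref{chain} shows that
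\begin{equation}\label{gains}
\sum_Y\pi_Y(g_Y-4n)\leq H(S\mid X)+I(X;S)=H(S).
\end{equation}

Inequality \eqref{loc} holds at every internal node that is not atomic. At an atomic node, we have instead
\[ h_Y\leq\log2\leq\theta'(g_Y-4n)+8n+1. \]
Each atomic node $Y$ has a child which is a leaf of probability at least $\pi_Y/2$, and these leaves are distinct. Hence the sum of $\pi_Y$ over the atomic nodes is at most $2$. Summing over the tree, and using \eqref{chain} and \eqref{gains}, we obtain
\[ H(X)\leq(\theta+C_1\eps)H(S)+\eps^{-C_1/\eps}\big(I(X;S)+I(X;S+X)\big)+16n+2 \]
for all sufficiently small $\eps$. Replacing $\eps$ by a small constant multiple of itself gives the stated inequality for every $\eps\in(0,1)$.
\end{proof}

\end{document}
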